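\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\title[Smooth Mori structures on the double space]
{Smooth Mori structures on the double space of index 2.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZA}{{\mathbb Z}}
\newcommand{\QA}{{\mathbb Q}}
\newcommand{\CA}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathop{\rm val}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\ev}{{\rm ev}}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{abstract}
We find all smooth Mori fibrations over a curve or a surface that are
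birational to a general double space of index 2. They are the pencils of
del Pezzo surfaces of degree 2 and 3 predicted by Grinenko.
\end{abstract}
\maketitle

\section{Notions and results.}
\label{sec1}

We work over $\CA$. A {\it Mori fibration} is a projective variety $V$ with
$\QA$-factorial terminal singularities, together with a $K_V$-negative
extremal contraction $V\to S$ such that $\dim S<\dim V$. The birational
classification of uniruled threefolds asks for the list of Mori fibrations in
each birational class.

For smooth pencils of del Pezzo surfaces of degree 1 and 2 this problem was
studied by Pukhlikov \cite{Pu1} and Grinenko \cite{Gr1,Gr2}. Most of these
pencils are birationally rigid. The hardest exceptions come from two Fano
threefolds of index 2. The first is the double cone over the Veronese surface.
Its smooth Mori models were conjectured in \cite{Gr1} and determined in
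\cite{Gr4}. The second is the {\it double space of index 2}, or quartic double
solid: the double cover $U\to\PP^3$ branched along a smooth quartic. The method
of maximal singularities handles its general analogues of dimension at least 5
\cite{Pu2}, but has not succeeded for $U$.

Pencils of planes give two kinds of fibrations birational to $U$.

\smallskip
\noindent{\bf Degree 2.} Let $l=\{u_0=u_1=0\}$ be a line in $\PP^3$, and write
$U$ as $w^2=g_4(x_0,x_1,u_0,u_1)$. The substitution $u_j=t_jx_2$ blows up the
preimage of $l$. It gives a pencil $V_l\to\PP^1_{(t_0:t_1)}$ of del Pezzo
surfaces of degree 2, provided the preimage of $l$ is smooth. We use the
notation $V_l$ for every $l$.

\smallskip
\noindent{\bf Degree 3.} Let $\Gamma\subset U$ be a line. In suitable
coordinates on $\PP(1,1,1,1,2)$ we have $\Gamma=\{u_0=u_1=w=0\}$, and $U$ is
given by
\begin{equation}
\label{eq_line}
 w^2+w\,g_2(x_1,x_2,u_0,u_1)+g_4(x_1,x_2,u_0,u_1)=0,\qquad g_4\in(u_0,u_1).
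\end{equation}
Substitute $u_j=t_jx_3$, $w=x_0x_3$ and divide by $x_3$. The result is a pencil
$W_\Gamma\to\PP^1$ of cubic surfaces.

\smallskip
Grinenko conjectured that pencils of planes account for all Mori structures on
$U$ other than $U$ itself \cite{Gr3}, and later found additional structures
\cite{Gr5}. We show that the conjectured list is correct for smooth fibrations.

\begin{theorem}
\label{main_th}
Let $U$ be a general double space of index 2, and $V/S$ a smooth Mori fibration
birational to $U$.
\begin{itemize}
\item[(i)] If $\dim S>0$, then $V/S$ is isomorphic to $V_l/\PP^1$ for a line
$l\subset\PP^3$, or to $W_\Gamma/\PP^1$ for a line $\Gamma\subset U$.
\item[(ii)] If $S$ is a point, then either $V\cong U$, or $V$ is a Fano
threefold of index 1 and degree 10.
\end{itemize}
\end{theorem}

This falls short of a full description of the birational class of $U$ in two
respects. Singular models are not classified, and the second alternative in
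(ii) is not excluded here.

The word ``general'' means that the principally polarized intermediate Jacobian
$J(U)$, of dimension 10, has two properties:
\begin{itemize}
\item[(G1)] it is indecomposable and is not the Jacobian of a curve;
\item[(G2)] it determines $U$ among smooth double spaces of index 2.
\end{itemize}
Both hold on a dense open subset of the moduli space. For (G1), $J(U)$ is not a
Jacobian by \cite{Vo}, it is simple for very general $U$ because the monodromy
is Zariski dense in the symplectic group, and decomposability is a closed
condition. Property (G2) is the generic Torelli theorem \cite{De}.

In place of maximal singularities we use an invariant due to Katzarkov,
Kontsevich, Pantev and Yu \cite{KKPY}, in the form given by Cai \cite{Cai}.
Let $X$ be a smooth projective rationally connected threefold. Consider
$H^{\ev}(X)$ with the big quantum product, over the algebraic closure of the
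fraction field of its ring of coefficients (see \cite[\S2]{CKPZ}).

\begin{definition}
The number $m(X)$ is the largest algebraic multiplicity of an eigenvalue of
multiplication by the Euler field in this algebra.
\end{definition}

If the algebra has a local factor of dimension $k$, then $m(X)\ge k$. The
largest multiplicity cannot decrease when the coefficients are specialized.

By Iritani's theorem \cite{Ir}, blowing up a point or a smooth curve preserves
the existing multiplicities and adds new ones, each at most 2. Together with
weak factorization this gives the following statement (\cite{KKPY}; see also
the proof of \cite[Theorem 5.6]{Cai}).

\begin{proposition}
\label{prop_inv}
The condition $m(X)\le2$ is a birational invariant of smooth projective
rationally connected threefolds.
\end{proposition}

Cavenaghi, Katzarkov, Pomerleano and Zhang used this invariant to prove
Shokurov's conjecture on conic bundles \cite{CKPZ}. Related decompositions for
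toric complete intersections are studied in \cite{BGKM}. The main step towards
Theorem \ref{main_th} is the following counterpart of \cite{CKPZ} for del Pezzo
fibrations. It needs no generality assumption and no positivity of $-K_V$.

\begin{theorem}
\label{mult_th}
Let $V/\PP^1$ be a smooth Mori fibration into del Pezzo surfaces of degree
$d\le3$. If $(-K_V)^3\le 2d$, then $m(V)\ge4$.
\end{theorem}

Since $m(U)\le2$, this leaves eight families, which we examine one by one.
Theorem \ref{mult_th} is proved in section \ref{sec2}, and Theorem
\ref{main_th} in section \ref{sec3}.

\section{Smooth pencils of del Pezzo surfaces of degree at most 3.}
\label{sec2}

\subsection{The toric construction.}

Let $V/\PP^1$ be a smooth Mori fibration of degree $d\le3$. Put
$$
\begin{array}{c|c|c}
 d & (w_0,w_1,w_2,w_3) & h\\ \hline
 3 & (1,1,1,1) & 3\\
 2 & (1,1,1,2) & 4\\
 1 & (1,1,2,3) & 6
\end{array}
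$$
so that $\sum w_i=h+1$. The relative anticanonical algebra presents $V$ as a
hypersurface of relative degree $h$ in a toric $\PP(w_0,\dots,w_3)$-bundle
$P\to\PP^1$ (see \cite{Co,Gr1,Gr3}). We regard $P$ as a smooth toric stack with
Cox coordinates $t_0,t_1,x_0,\dots,x_3$. For $d=2$ and $d=1$ respectively, the
equation is
$$
 x_3^2=f_4(x_0,x_1,x_2),\qquad
 x_3^2=x_2^3+x_2f_4(x_0,x_1)+f_6(x_0,x_1),
$$
where the coefficients of $f_4,f_6$ are forms in $t_0,t_1$. In particular, $V$
avoids the points of $P$ with non-trivial stabilizer.

Let $F$, $D_i$ and $N$ be the classes of a fiber, of $\{x_i=0\}$ and of $V$. We
use the same letters for their restrictions to $V$. Define rational numbers
$a_i$ and $\kappa$ by
$$
 D_i=\frac{w_i}{h}N-a_iF,\qquad \kappa=\sum a_i-2 .
$$
For each monomial $\prod x_i^{m_i}$ of weight $h$, the number $\sum m_ia_i$ is
an integer. It is the degree in $t_0,t_1$ of the coefficient of this monomial,
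so the monomial is absent when $\sum m_ia_i<0$. The equations above show that
$a_i=0$ whenever $w_i>1$. We order the variables of weight 1 so that their
$a_i$ do not decrease.

By adjunction, $-K_V=N/h-\kappa F$. The relation $\prod D_i=0$ on $P$ gives
$(N/h)^3=d(\kappa+2)$ on $V$, while $(N/h)^2F=d$. Hence
\begin{equation}
\label{eq_K3}
 (-K_V)^3=2d(1-\kappa).
\end{equation}
Thus the hypothesis of Theorem \ref{mult_th} means that $\kappa\ge0$. The
remaining families are known (compare \cite{Gr1,BCZ}); we list them in the
present notation.

\begin{lemma}
\label{list_lemma}
If $\kappa<0$, then $a=(a_0,a_1,a_2,a_3)$ is one of the following:
$$
\begin{array}{llll}
d=1: & 1)\ (0,1,0,0); && \\[3pt]
d=2: & 2)\ (0,0,1,0), & 3)\ (\frac12,\frac12,\frac12,0), &
       4)\ (-\frac12,\frac12,\frac32,0);\\[3pt]
d=3: & 5)\ (0,0,0,1), & 6)\ (\frac13,\frac13,\frac13,\frac13), &
       7)\ (-\frac13,\frac23,\frac23,\frac23),\\[3pt]
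     & 8)\ (-\frac23,\frac13,\frac13,\frac43). &&
\end{array}
$$
\end{lemma}

\noindent{\sc Proof.} We have $\sum a_i<2$. The generic fiber is smooth and has
Picard number 1. In particular $a\ne0$, because for $a=0$ the variety $V$ is a
product.

Let $d=1$. The monomials $x_ix_2x_3$ show that $a_0,a_1\in\ZA$. Smoothness at
$(1:0:0:0)$ requires $5a_0+a_1\ge0$. So $a_0<0$ would give $a_0+a_1\ge4$, and we
obtain 1).

Let $d=2$. The monomials $x_ix_jx_3$ show that $a_0,a_1,a_2$ all lie in $\ZA$ or
all lie in $\frac12+\ZA$. The quartic $f_4$ is not divisible by $x_2$, so
$a_1\ge0$. It is not singular at $(1:0:0)$, so $3a_0+a_2\ge0$. If $a_0\ge0$ we
obtain 2) and 3). If $a_0<0$, the inequality $2>\sum a_i\ge-2a_0+a_1$ leaves
only 4).

Let $d=3$. Then $3a_i\in\ZA$ and $a_i-a_j\in\ZA$. The generic fiber does not
contain the line $x_2=x_3=0$, so $a_1\ge0$. It is not singular at $(1:0:0:0)$,
so $2a_0+a_3\ge0$. If $a_0\ge0$ we obtain 5) and 6). If $a_0<0$, the inequality
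$2>\sum a_i\ge-a_0+a_1+a_2$ leaves 7), 8) and $(-1,0,0,2)$. In the last case the
equation restricts on the plane $x_3=0$ to a cubic form in $x_1,x_2$ with
constant coefficients. Then the generic fiber contains a line, which is
impossible. \qed

\subsection{Relations in the quantum algebra.}

Put $H=D_0+cF$ for an integer $c\gg0$. Then $H$ is ample, and $H,F$ is a basis
of $\Pic P$. A curve class $\beta$ is identified with the pair
$(\ell,n)=(H\beta,F\beta)\in\ZA^2$, and we write ${\bf Q}^\beta=Q^\ell q^n$.
The classes
$$
 1,\ H,\ F,\ H^2,\ HF,\ H^2F
$$
form a basis of $H^{\ev}(V)$. So the big quantum algebra of $V$ is defined over
$R=\CA[[Q,q,s_0,\dots,s_3]]$, where the $s_i$ are the coordinates dual to
$1,H^2,HF,H^2F$. Let $\mathfrak m$ be the maximal ideal of $R$, and put
$$
 \Phi(H,F)=s_0+s_1H^2+s_2HF+s_3H^2F .
$$
For $\gamma=(\ell,n)$ we write $\partial_\gamma=\ell\,\partial_H+n\,\partial_F$.

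\begin{lemma}
\label{rel_lemma}
There are an $R$-algebra $A$, obtained from the big quantum algebra of $V$ by an
automorphism of $R$, and a linear map $D\mapsto\wh D$ from $H^2(V,\QA)$ to $A$,
with the following properties.
\begin{itemize}
\item[a)] $\wh D\equiv D \bmod \mathfrak m$, and $\wh N,\wh F$ generate $A$
over $R$.
\item[b)] Modulo $q$, multiplication by $\wh F$ is the cup product with $F$.
\item[c)] For every $\gamma\in\ZA_{\ge0}^2$,
\begin{equation}
\label{eq_rel}
 \wh F^{\,2F\gamma}\prod_i\wh D_i^{\,D_i\gamma}
   =\eps_\gamma\,{\bf Q}^\gamma\,\wh N^{\,N\gamma},
 \qquad \eps_\gamma=\exp\bigl((\partial_\gamma\Phi)(\wh H,\wh F)\bigr),
\end{equation}
where factors with negative exponents are moved to the other side. The element
$\eps_\gamma$ is a unit of $A$.
\item[d)] If $d=2$ and $N\gamma\ge0$, then \eqref{eq_rel} remains true after
cancelling $\wh D_3^{\,D_3\gamma}=(\wh N/2)^{N\gamma/2}$ on both sides.
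\end{itemize}
\end{lemma}

\noindent{\sc Proof.} The class $N$ need not be nef, so we use Wang's mirror
theorem without convexity \cite[Theorem 1.1]{Wa}. It says that $-zI(-z)$ lies on
Givental's Lagrangian cone of $V$, where
$$
 I(z)=\sum_{\beta=(\ell,n)}{\bf Q}^\beta\,
        e^{\Phi(H+\ell z,\,F+nz)/z}\,I_\beta
$$
and the $I_\beta$ are explicit classes. Only integral $\beta$ occur, since $V$
has no twisted sectors.

To write $I_\beta$ down, let $j:V\to P$ be the embedding. The map $j^*$ is onto
$H^{\ev}(V)$, so $j_*$ is injective on $H^{\ev}(V)$ by duality. For a divisor
class $L$ and $r\in\ZA$ put
$$
 [L]_r=\frac{\prod_{k\le r}(L+kz)}{\prod_{k\le0}(L+kz)} .
$$
Wang's formula gives
$$
 j_*I_\beta=T_\beta,\qquad
 T_\beta=\frac{N\,[N]_{N\beta}}{[F]_{n}^2\,\prod_i[D_i]_{D_i\beta}} .
$$
Here $T_\beta$ is a rational function of $H,F,z$ whose denominator is a product
of forms $L+kz$ with $k\ne0$. It therefore defines a class on $P$. This class
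vanishes if $n<0$ or if all $D_i\beta$ are negative, so we may sum over all
$\beta\in\ZA^2$.

We now apply the usual description of points of the cone \cite{CoG}. There are
$\tau\in H^{\ev}(V)\otimes\mathfrak m$ and a series $v\equiv1 \bmod\mathfrak m$,
with coefficients in $H^{\ev}(V)[z]$, such that $I={\sf S}_\tau v$. Here
${\sf S}_\tau={\rm Id}+O(1/z)$ is the inverse fundamental solution of the
quantum connection. Let $A=(H^{\ev}(V)\otimes R,\star_\tau)$, and put
$$
 \wh H=H+Q\partial_Q\tau,\qquad \wh F=F+q\partial_q\tau .
$$
For the commuting operators $\theta_H=H+zQ\partial_Q$ and
$\theta_F=F+zq\partial_q$, the quantum differential equation and the divisor
equation give
\begin{equation}
\label{eq_conj}
 \theta_H\,{\sf S}_\tau={\sf S}_\tau\,(zQ\partial_Q+\wh H\star_\tau),\qquad
 \theta_F\,{\sf S}_\tau={\sf S}_\tau\,(zq\partial_q+\wh F\star_\tau).
\end{equation}

Modulo $(Q,q)$ we have $I=e^{\Phi(H,F)/z}$, so $\tau\equiv\Phi(H,F)$. Denote the
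coordinates of $\tau$ by $\tau_H,\tau_F,\tau_0,\dots,\tau_3$. Then
$$
 Q\mapsto Qe^{\tau_H},\qquad q\mapsto qe^{\tau_F},\qquad s_i\mapsto\tau_i
$$
is an automorphism of $R$, and it carries the big quantum algebra to $A$.
Assertion a) follows from Nakayama's lemma. Modulo $q$ we have $\wh F=F$, and
only classes with $F\beta=0$ contribute to the product. So b) follows from the
divisor axiom.

Fix $\gamma$. Clearing denominators in $T_\beta/T_{\beta-\gamma}$, we find
products of linear forms $P_\pm(H,F,z)$, independent of $\beta$, such that
$$
 P_+(H+\ell z,F+nz,z)\,T_\beta=P_-(H+\ell z,F+nz,z)\,T_{\beta-\gamma}.
$$
At $z=0$ the polynomials $P_+$ and $P_-$ become the monomials in $F,D_i,N$ on
the left and on the right of \eqref{eq_rel}. Since $j_*$ is injective, the
classes $I_\beta$ satisfy the same recurrence. With
$\theta=(\theta_H,\theta_F)$ this reads
$$
 P_+(\theta,z)\,I=P_-(\theta,z)\,
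  \exp\Bigl(\frac{\Phi(\theta)-\Phi(\theta-\gamma z)}{z}\Bigr)\,{\bf Q}^\gamma I .
$$
The exponent is a polynomial in $\theta,z$ and is linear in the $s_i$. Use
\eqref{eq_conj}, remove ${\sf S}_\tau$ and put $z=0$. We get \eqref{eq_rel}
multiplied by the unit $v|_{z=0}$. This proves c).

If $d=2$, then $D_3=N/2$. For $N\gamma\ge0$, each linear factor of $P_+$ that
comes from $D_3$ is proportional to a factor of $P_-$ that comes from $N$. The
recurrence for $T_\beta$ is an identity of rational functions, so these factors
can be cancelled before passing to cohomology. This proves d). \qed

\subsection{Results about multiplicities.}

Let $K$ be the algebraic closure of the fraction field of $R$. Let $\val$ be an
extension to $K$ of the $q$-adic valuation, so that $\val q=1$ and $\val Q=0$.

The local factors of $A_K=A\otimes_RK$ correspond to the characters
$\chi:A\to K$. We call the dimension of a factor the {\it length} of its
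character. By Lemma \ref{rel_lemma} a), a character is determined by
$$
 e=\chi(\wh N),\qquad f=\chi(\wh F).
$$
The values of $\chi$ are integral over $R$. So they have non-negative valuation,
and units of $A$ go to elements of valuation 0. Since $\wh F^2\in qA$, we always
have $\val f>0$. Call $\chi$ {\it small} if also $\val e>0$.

For $\gamma=(1,0)$ relation \eqref{eq_rel} is
\begin{equation}
\label{eq_fib}
 \prod_i\wh D_i^{\,w_i}=\eps_{(1,0)}\,Q\,\wh N^h .
\end{equation}

\begin{lemma}
\label{count_lemma}
The total length of the small characters is at least 4.
\end{lemma}

\noindent{\sc Proof.} Put $R_0=R/qR$ and $B=A/(q,\wh F)$. By Lemma
\ref{rel_lemma} b), the algebra $B$ is free of rank 3 over $R_0$, and there is
an exact sequence of $A$-modules
$$
 0\longrightarrow B\stackrel{\wh F}{\longrightarrow}A/qA\longrightarrow B
 \longrightarrow0 .
$$
The elements $1,\wh N,\wh N^2$ form a basis of $B$. Hence $B=R_0[X]/(g)$, where
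$g$ is the characteristic polynomial of $\wh N$ on $B$.

In $B$ we have $\wh H=\wh N/h$ and $\wh D_i=w_i\wh N/h$. So \eqref{eq_fib}
becomes
$$
 \wh N^h\bigl(b\wh N-Q\exp(2s_1\wh N/h)\bigr)=0,\qquad b=\prod_i(w_i/h)^{w_i}.
$$
By Weierstrass preparation in $R_0[[X]]$, the series $bX-Q\exp(2s_1X/h)$ is a
unit times $X-\lambda$ for some $\lambda\in R_0$. The element $\wh N$ is
topologically nilpotent, so $\wh N^h(\wh N-\lambda)=0$ in $B$. Thus the cubic
$g$ divides $X^h(X-\lambda)$, and $X^2$ divides $g$.

It follows that the characteristic polynomial of $\wh N$ on $A$ is divisible by
$X^4$ modulo $q$. So at least four of its roots, counted with multiplicity,
have positive valuation. \qed

\begin{lemma}
\label{val_lemma}
Let $\chi$ be a small character with $(e,f)\ne(0,0)$. Then $f\ne0$,
$\val e>\val f$, and $-\kappa\,\val f=1$.
\end{lemma}

\noindent{\sc Proof.} Put $\delta_i=\chi(\wh D_i)=\frac{w_i}{h}e-a_if$. Suppose
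that $e\ne0$ and $\val e\le\val f$. Then $\val\delta_i\ge\val e$ for all $i$, and
\eqref{eq_fib} gives $(h+1)\val e\le h\val e$. This is impossible, as
$\val e>0$. So $f\ne0$ and $\val e>\val f$. Consequently
$\val\delta_i=\val f$ whenever $a_i\ne0$.

Let $\gamma$ be the class with $F\gamma=h$ and $N\gamma=0$. Then
$D_i\gamma=-ha_i$. Since $ha_0\in\ZA$ and $c\gg0$, we have
$\gamma\in\ZA_{\ge0}^2$. Relation \eqref{eq_rel} for this class involves neither
$\wh N$ nor the $\wh D_i$ with $a_i=0$. Applying $\chi$ and taking valuations, we
obtain
$$
 h\Bigl(2-\sum a_i\Bigr)\val f=h ,
$$
which is the last assertion. \qed

\medskip
\noindent{\sc Proof of Theorem \ref{mult_th}.} By \eqref{eq_K3} we have
$\kappa\ge0$. Lemma \ref{val_lemma} shows that the only possible small character
is $e=f=0$. By Lemma \ref{count_lemma} it exists and has length at least 4. So
the big quantum algebra has a local factor of dimension at least 4. \qed

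\medskip
One family with $\kappa<0$ yields to the same argument. It is birational to a
singular double cone over the Veronese surface \cite{Gr1}.

\begin{proposition}
\label{prop_node}
In case 4) of Lemma \ref{list_lemma} we have $m(V)\ge3$.
\end{proposition}

\noindent{\sc Proof.} Here $\kappa=-\frac12$ and
$$
 D_0=\tfrac14N+\tfrac12F,\qquad D_1=\tfrac14N-\tfrac12F,\qquad
 D_2=\tfrac14N-\tfrac32F .
$$
Apply Lemma \ref{rel_lemma} d) to the classes with $(F\gamma,N\gamma)=(0,4)$ and
$(1,2)$. We get
\begin{equation}
\label{eq_node}
 \wh D_0\wh D_1\wh D_2=4\eps\,Q\,\wh N^2,\qquad
 \wh F^2\wh D_0=2\eps'Q^{c+1}q\,\wh N\wh D_2
\end{equation}
with units $\eps,\eps'\in A$. For a small character with $(e,f)\ne(0,0)$, Lemma
\ref{val_lemma} gives $\val f=2$. The first relation then gives $\val e=3$.

Let $A'$ be the product of the local factors of all such characters. By Lemma
\ref{count_lemma} it suffices to prove that $\dim A'\le1$.

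Let $O\subset K$ be the valuation ring, with maximal ideal $\mathfrak n$. Put
$x=\wh F/q^2$, $y=\wh N/q^3$ and $C=O[x,y]\subset A'$. The eigenvalues of $x$ and
$y$ are units of $O$. So $x$ and $y$ are integral over $O$ and invertible in
$C$. They generate $A'$ over $K$, so $C$ is a free $O$-module of rank
$\dim A'$. The image of $A=R[\wh N,\wh F]$ in $A'$ lies in $O+\mathfrak nC$.

Divide both relations \eqref{eq_node} by $q^6$. In $C/\mathfrak nC$ they give
$$
 x^3=c_1y^2,\qquad x^2=c_2y,
$$
with non-zero $c_1,c_2\in O/\mathfrak n$. As $x$ and $y$ are invertible, both are
scalars. Hence $C$ has rank at most 1. \qed

\begin{remark}
Since $m(\PP^3)=1$, every $V$ as in Theorem \ref{mult_th} is non-rational. For
general members of the families of degree 3 this is due to Cheltsov \cite{Ch}.
\end{remark}

\section{The double space of index 2.}
\label{sec3}

From now on $U$ satisfies (G1) and (G2). By (G1) and the theorem of Clemens and
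Griffiths \cite{CG}, $J(U)$ is a principally polarized direct factor of $J(X)$
for every smooth projective $X$ birational to $U$. In particular,
\begin{equation}
\label{eq_h12}
 h^{1,2}(X)\ge10,\quad\mbox{and $J(X)\cong J(U)$ if equality holds.}
\end{equation}

\subsection{Conic bundles.}

\begin{lemma}
\label{U_lemma}
Every smooth projective $X$ birational to $U$ has $m(X)\le2$.
\end{lemma}

\noindent{\sc Proof.} By Proposition \ref{prop_inv} we may take $X=U$. Let $H$ be
the ample generator of $\Pic U$. The small $I$-function of the quartic
$U\subset\PP(1,1,1,1,2)$ has coefficients
$I_n=[4H]_{4n}/([H]_n^4[2H]_{2n})$. They satisfy
$$
 (H+nz)^4I_n=4\bigl(4H+(4n-1)z\bigr)\bigl(4H+(4n-3)z\bigr)I_{n-1}.
$$
The index of $U$ is 2, so the mirror map is trivial and the small quantum
algebra is $\CA[Q][H]/(H^4-64QH^2)$. At this specialization the Euler field
$2H$ has eigenvalues $0,0,\pm16\sqrt Q$. So $m(U)\le2$. \qed

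\medskip
The next lemma is a direct consequence of \cite[Theorem B]{CKPZ}. That theorem
concerns a standard conic bundle $X$ over a rational surface $S$ with
discriminant $\Delta$. It gives $m(X)\ge\rho(S)+2\ge3$ when $2K_S+\Delta$ is nef.

\begin{lemma}
\label{conic_lemma}
The variety $U$ is not birational to a fibration into rational curves.
\end{lemma}

\noindent{\sc Proof.} Otherwise $U$ is birational to a standard conic bundle
$X/S$, and $S$ is rational. By \eqref{eq_h12} the threefold $X$ is not rational,
so $\Delta\ne0$. We use the usual reduction of the base (see \cite{Pr} and
\cite[\S4]{CKPZ}).

Let $E\subset S$ be a $(-1)$-curve with $(2K_S+\Delta)E<0$, that is,
$\Delta E\le1$. If $E\subset\Delta$, then $E$ meets the rest of $\Delta$ in
exactly two points, because the discriminant double cover is non-trivial over
$E$. In every case, after contracting $E$ the discriminant is still nodal, and
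its cover is still ramified at the branches of the nodes. So the same conic over
$\CA(S)$ has a standard model over the new base \cite[Proposition 3.10]{Pr}.
Repeating this, we reach one of three cases.

If $2K_S+\Delta$ is nef, then $m(X)\ge3$, contrary to Lemma \ref{U_lemma}. If $S$
is ruled and $\Delta$ has degree at most 3 on the rulings, then $X$ is rational
by a theorem of Iskovskikh (see \cite{Pr}). If $S=\PP^2$ and $\deg\Delta\le5$,
then $h^{1,2}(X)=p_a(\Delta)-1\le5$ by \cite{Be}. The last two cases contradict
\eqref{eq_h12}. \qed

\subsection{Pencils of del Pezzo surfaces.}

We prove Theorem \ref{main_th} (i). By Lemma \ref{conic_lemma} the base is a
curve. It is $\PP^1$, because $U$ is rationally connected. Del Pezzo fibrations
of degree at least 5 over $\PP^1$ are rational, and those of degree 4 are
birational to conic bundles (see \cite{Pr}). So $d\le3$.

By Lemma \ref{U_lemma} and Theorem \ref{mult_th} we have $\kappa<0$. It remains
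to go through the list of Lemma \ref{list_lemma}.

\smallskip
\noindent{\bf Case 1).} The substitution $u_j=t_jx_1$ presents $V$ as the
preimage of a sextic $Y\subset\PP(1,1,1,2,3)$ under the blow-up of
$\{u_0=u_1=0\}$. The equation of $V$ is the pull-back of the equation of $Y$, so
smoothness of $V$ implies smoothness of $Y$. Thus $Y$ is a smooth Fano threefold
of index 2 and degree 1. By Grinenko's theorem \cite{Gr4}, its only Mori
structures are $Y$ itself and pencils of del Pezzo surfaces of degree 1. So $Y$
is not birational to $U$.

\smallskip
\noindent{\bf Cases 3), 5), 6), 7).} In case 3) the equation is a quadratic form
in $t_0,t_1,x_3$, and in case 7) it is a quadratic form in $t_0,t_1,x_0$. In both
cases the other three coordinates define a rational map to $\PP^2$ whose fibers
are conics. In case 6) the equation is linear in $t_0,t_1$, so $V$ is rational.

In case 5) the substitution $u_j=t_jx_3$ shows that $V$ is birational to a cubic
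hypersurface in $\PP^4$. A singular cubic is ruled, and a smooth one is
birational to a conic bundle by projection from a line. So all four cases are
excluded by Lemma \ref{conic_lemma}.

\smallskip
\noindent{\bf Case 4).} This is excluded by Proposition \ref{prop_node} and Lemma
\ref{U_lemma}.

\smallskip
\noindent{\bf Cases 2) and 8).} In case 2) the degree of each coefficient equals
the exponent of $x_2$. So the equation of $V$ is
$$
 x_3^2=g_4(x_0,x_1,t_0x_2,t_1x_2)
$$
for a quartic form $g_4$. Thus $V$ is the variety $V_l$ built from the quartic
$U'=\{w^2=g_4\}\subset\PP(1,1,1,1,2)$.

In case 8), let $x$ stand for either of $x_1,x_2$. The possible monomials and the
degrees of their coefficients are
$$
\begin{array}{c|c|c|c|c|c|c|c}
 x_0^2x_3 & x_0x^2 & x_0xx_3 & x_0x_3^2 & x^3 & x^2x_3 & xx_3^2 & x_3^3\\ \hline
 0&0&1&2&1&2&3&4
\end{array}
$$
The monomial $x_0^2x_3$ occurs, since the generic fiber is smooth. Multiply the
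equation by $x_3$ and put $w=x_0x_3$, $u_j=t_jx_3$. After scaling we obtain an
equation of the form \eqref{eq_line}. Thus $V$ is the variety $W_\Gamma$ built
from a quartic $U'\subset\PP(1,1,1,1,2)$ and a line $\Gamma\subset U'$.

In both cases $U'$ is a double cover of $\PP^3$ birational to $U$. Suppose that
its branch quartic has a singular point. Then the preimages of the lines through
this point give a fibration into rational curves, contrary to Lemma
\ref{conic_lemma}. So $U'$ is smooth and $h^{1,2}(U')=10$. By \eqref{eq_h12} we
have $J(U')\cong J(U)$, and (G2) gives $U'\cong U$. This proves (i). \qed

\subsection{Fano threefolds.}

We prove Theorem \ref{main_th} (ii). Now $V$ is a smooth Fano threefold with
$\rho(V)=1$ and $h^{1,2}(V)\ge10$. By the classification \cite{IP}, either $V$
has index 2 and degree 1 or 2, or $V$ has index 1 and
$(-K_V)^3\in\{2,4,6,8,10\}$.

Index 2 and degree 1 was excluded in case 1) above. Index 2 and degree 2 gives
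$V\cong U$, by \eqref{eq_h12} and (G2).

Let the index be 1. For $(-K_V)^3=2$ or $4$ the variety $V$ is birationally
rigid \cite{IM,Is}. For $(-K_V)^3=8$ it is an intersection of three quadrics,
which is birational to a conic bundle \cite{Be}. So these cases do not occur.

For $(-K_V)^3=6$ it is an intersection of a quadric and a cubic in $\PP^5$. The
proof of Lemma \ref{rel_lemma} applies with one Novikov variable and
$I_n=[2H]_{2n}[3H]_{3n}/[H]_n^6$. It shows that the big quantum algebra, of rank
4, is generated by an element $\wh H$ with $\wh H^6=108\,\eps\,Q\,\wh H^5$. Here
$\eps$ is a unit given by a power series in $\wh H$. As in Lemma
\ref{count_lemma}, the characteristic polynomial of $\wh H$ divides
$X^5(X-\lambda)$ for some $\lambda$. So there is a local factor of dimension at
least 3, contrary to Lemma \ref{U_lemma}.

Only $(-K_V)^3=10$ remains. This completes the proof of Theorem
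\ref{main_th}. \qed

\begin{thebibliography}{BGKM}

\bibitem[Be]{Be} A.~Beauville, {\it Vari\'et\'es de Prym et jacobiennes
interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 10} (1977), 309--391.

\bibitem[BGKM]{BGKM} M.~Brockhof, G.~Galindo, L.~Katzarkov, P.~A.~Muniz Martins,
{\it On the atomic decomposition of complete intersections in toric varieties},
arXiv:2611.16068.

\bibitem[BCZ]{BCZ} G.~Brown, A.~Corti, F.~Zucconi, {\it Birational geometry of
3-fold Mori fibre spaces}, arXiv:math/0307301.

\bibitem[Cai]{Cai} J.~Cai, {\it The quartic threefold is symplectically
irrational}, arXiv:2605.29143.

\bibitem[CKPZ]{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano, Z.~Zhang,
{\it An atomic approach to Shokurov's conic-bundle conjecture},
arXiv:2610.41174.

\bibitem[Ch]{Ch} I.~Cheltsov, {\it Nonrational del Pezzo fibrations},
Adv. Geom. {\bf 8} (2008).

\bibitem[CG]{CG} C.~H.~Clemens, P.~A.~Griffiths, {\it The intermediate Jacobian
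of the cubic threefold}, Ann. of Math. {\bf 95} (1972), 281--356.

\bibitem[CoG]{CoG} T.~Coates, A.~Givental, {\it Quantum Riemann--Roch, Lefschetz
and Serre}, Ann. of Math. {\bf 165} (2007), 15--53.

\bibitem[Co]{Co} A.~Corti, {\it Del Pezzo surfaces over Dedekind schemes},
Ann. of Math. {\bf 144} (1996), 641--683.

\bibitem[De]{De} O.~Debarre, {\it Sur le th\'eor\`eme de Torelli pour les solides
doubles quartiques}, Compositio Math. {\bf 73} (1990), 161--187.

\bibitem[Gr1]{Gr1} M.~Grinenko, {\it Birational properties of pencils of del
Pezzo surfaces of degree 1 and 2}, Sb. Math. {\bf 191} (2000);
arXiv:math/0002252.

\bibitem[Gr2]{Gr2} M.~Grinenko, {\it Birational properties of pencils of del
Pezzo surfaces of degrees 1 and 2. II}, Sb. Math. {\bf 194} (2003).

\bibitem[Gr3]{Gr3} M.~Grinenko, {\it Birational models of del Pezzo fibrations},
arXiv:math/0209394.

\bibitem[Gr4]{Gr4} M.~Grinenko, {\it Mori structures on a Fano threefold of
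index 2 and degree 1}, Proc. Steklov Inst. Math. {\bf 246} (2004).

\bibitem[Gr5]{Gr5} M.~Grinenko, {\it New Mori structures on a double space of
index 2}, Russian Math. Surveys {\bf 59} (2004).

\bibitem[Ir]{Ir} H.~Iritani, {\it Quantum cohomology of blowups},
arXiv:2307.13555.

\bibitem[Is]{Is} V.~A.~Iskovskikh, {\it Birational automorphisms of
three-dimensional algebraic varieties}, J. Soviet Math. {\bf 13} (1980),
815--868.

\bibitem[IM]{IM} V.~A.~Iskovskikh, Yu.~I.~Manin, {\it Three-dimensional quartics
and counterexamples to the L\"uroth problem}, Mat. Sb. {\bf 86} (1971),
140--166.

\bibitem[IP]{IP} V.~A.~Iskovskikh, Yu.~G.~Prokhorov, {\it Fano varieties},
Encyclopaedia Math. Sci. {\bf 47}, Springer, 1999.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu,
{\it Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.

\bibitem[Pr]{Pr} Yu.~G.~Prokhorov, {\it The rationality problem for conic
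bundles}, Russian Math. Surveys {\bf 73} (2018), 375--456.

\bibitem[Pu1]{Pu1} A.~V.~Pukhlikov, {\it Birational automorphisms of algebraic
threefolds with a pencil of del Pezzo surfaces}, Izv. Math. {\bf 62} (1998).

\bibitem[Pu2]{Pu2} A.~V.~Pukhlikov, {\it Birational geometry of Fano double
spaces of index two}, arXiv:0812.3863.

\bibitem[Vo]{Vo} C.~Voisin, {\it Sur la jacobienne interm\'ediaire du double
solide d'indice deux}, Duke Math. J. {\bf 57} (1988), 629--646.

\bibitem[Wa]{Wa} J.~Wang, {\it A mirror theorem for Gromov--Witten theory
without convexity}, arXiv:1910.14440.

\end{thebibliography}

\end{document}
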